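\documentclass[12pt, a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hyperfootnotes=false]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm0}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definit}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{hyp0}[thm0]{Hypothesis}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qp}{\Q_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\vrbar}{\overline{\varrho}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
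\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Art}{\mathrm{Art}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\JH}{\mathrm{JH}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\tv}{\mathrm{tr}}
\newcommand{\smat}[1]{\left( \begin{smallmatrix} #1 \end{smallmatrix} \right)}

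\title{Smith theory and locality for mod \texorpdfstring{$p$}{p} representations of \texorpdfstring{$\GL_n$}{GLn}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $n\geq 3$ be odd, $p>2n$ a prime number, $F$ a CM field containing the $p$-th roots of unity and $K$ a $p$-adic completion of $F$. A mod $p$ automorphic Galois representation $\rhobar$ (for the compact unitary group in $n$ variables) has a Hecke eigenspace, which is an admissible smooth representation of $\GL_n(K)$. We consider two such $\rhobar$, with large and independent images, whose restrictions to $\Gal(\overline K/K)$ are isomorphic and have only scalar endomorphisms. We prove that their eigenspaces have exactly the same irreducible constituents, supersingular ones included. The proof uses Smith theory to place both eigenspaces in one family of ordinary forms in $2n$ variables, and goes from one to the other along a projective line of Galois stable subspaces.
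\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $p$ be a prime number and $K$ a finite extension of $\Qp$. Beyond $\GL_2(\Qp)$, the candidates for a $p$-adic or mod $p$ Langlands correspondence for $\GL_n(K)$ are global. One starts from an automorphic Galois representation $\rho$ and takes its Hecke eigenspace $\Pi$ in a completed (or mod $p$) cohomology group. For this to be a local correspondence, $\Pi$ should determine $r:=\rho\vert_{\Gal(\overline K/K)}$ and, up to multiplicity, should depend on nothing else. The second property is called \emph{locality}. If $\rho'$ is unrelated to $\rho$, except that it has the same restriction $r$, why should its eigenspace resemble $\Pi$?\bigskip

For $\GL_2(\Qp)$ locality is a theorem of Emerton (\cite{Em11}), who compares $\Pi$ with a representation constructed locally. In other cases, the usual approach has been to compute a piece of $\Pi$ and to observe that the answer is local. In characteristic $0$, Ding (\cite{Di25}) and Breuil--Ding (\cite{BD25}) do this for crystalline $r$ in any dimension. They find a local finite length subrepresentation of the locally analytic vectors of $\Pi$ which, for $K=\Qp$, also determines $r$ (see \cite{He26a}, \cite{He26b} for other $r$). Its constituents are subquotients of principal series. In characteristic $p$, for $n=2$ and $K$ unramified, the diagram and the multivariable $(\varphi,\cO_K^\times)$-module of $\Pi$ are local under genericity assumptions (\cite{DL21}, \cite{BHHMS}). None of this pins down the supersingular constituents of $\Pi$. As recalled in the introduction of \cite{BH+26}, even for $n=2$ locality is not known for a single $\Pi$ when $K\ne\Qp$.\bigskip

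In this work we prove, for odd $n$ and for fields containing the $p$-th roots of unity, that the set of \emph{all} irreducible constituents of the mod $p$ eigenspace does not depend on the global Galois representation. We do not compute any of these constituents: the proof compares two eigenspaces directly.\bigskip

Let $F$ be a CM field with maximal totally real subfield $F^+$. The following is assumed throughout.

\begin{hyp0}\label{hyp}\
\begin{enumerate}[label=(\roman*)]
\item The integer $n\geq 3$ is odd and $p>2n$.
\item The field $F$ contains a primitive $p$-th root of unity $\zeta_p$, and the $p$-adic places of $F^+$ split in $F$.
\end{enumerate}
\end{hyp0}

We fix a place $\wp\mid p$ of $F^+$ and a place of $F$ above it, and set $K:=F^+_\wp$. Let $G/F^+$ be the unitary group of the standard hermitian form on $F^n$, so that $G(F^+_\wp)\cong\GL_n(K)$. By a \emph{level} we mean a compact open subgroup $U=\prod_{u\ne\wp}U_u$ of $G(\mathbb A_{F^+}^{\infty,\wp})$ which is hyperspecial at the inert places. For $\F$ a finite field of characteristic $p$ and $\rhobar:\Gal(\overline F/F)\rightarrow\GL_n(\F)$ continuous, we set
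\[\Pi(U,\rhobar):=\big\{f:G(F^+)\backslash G(\mathbb A_{F^+}^\infty)/U\longrightarrow\F\text{ locally constant}\big\}[\fm_{\rhobar}],\]
where $\fm_{\rhobar}$ is the ideal attached to $\rhobar$ in the Hecke algebra at almost all split places. It is an admissible smooth representation of $\GL_n(K)$. We write $\JH(-)$ for the set of isomorphism classes of irreducible subquotients. We say that $\rhobar$ has \emph{large image} if, up to conjugation, its image lies between $\SL_n(k)$ and $\F^\times\GL_n(k)$ for some subfield $k$ of $\F$. Our main result is:

\begin{thm0}[see \S~\ref{sec:main}]\label{thm:main}
Let $\rhobar,\rhobar':\Gal(\overline F/F)\rightarrow\GL_n(\F)$ be two representations with large image whose projectivizations have different kernels. Assume that their restrictions to $\Gal(\overline K/K)$ are isomorphic to the same representation $\rbar$, and that $\End_{\Gal(\overline K/K)}(\rbar)=\F$. Then, for all levels $U,U'$ such that $\Pi(U,\rhobar)$ and $\Pi(U',\rhobar')$ are non-zero, we have
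\[\JH\big(\Pi(U,\rhobar)\big)=\JH\big(\Pi(U',\rhobar')\big).\]
\end{thm0}

This applies for instance to every absolutely irreducible $\rbar$. There is no genericity assumption on $\rbar$, no assumption at the other $p$-adic places and no multiplicity one assumption. We do not need to know that the eigenspaces have finite length, or what their Gelfand--Kirillov dimension is.\bigskip

Theorem \ref{thm:main} falls short of full locality in several ways. It is a statement in characteristic $p$. It says nothing on the multiplicities of the constituents or on the extensions between them. The field $F$ is the same for $\rhobar$ and $\rhobar'$. Finally the method needs both $n$ odd and $\zeta_p\in F$ (see Remark \ref{rem:hyp}), so that $K$ contains $\Qp(\zeta_p)$.\bigskip

We now describe the proof. Write $\rhobar_1:=\rhobar$ and let $\rhobar_2$ be a twist of $\rhobar'$ by a suitable character which is trivial at $\wp$. We work on a compact unitary group in $2n$ variables, which fails to be quasi-split exactly at a well chosen set $\Omega$ of inert places. Let $\Ord$ be the space of its $p$-integral automorphic forms which are ordinary for the parabolic subgroup of type $(n,n)$, localized at $\rhobar_1\oplus\rhobar_2$. The group $\GL_n(K)$ acts on $\Ord$ as the \emph{first} block of the Levi subgroup at $\wp$. The center of the Levi subgroup (at a finite set of places) contains two elements $s_1,s_2$ of order $p$. Both are $\diag(1_n,\zeta_p1_n)$ away from $\wp$, and they differ by the exchange of the two blocks at $\wp$. The first ingredient is a mod $p$ endoscopic transfer which remembers the action of $\GL_n(K)$.

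\begin{thm0}[Theorem \ref{thm:smith}]\label{thm:smithintro}
For $i=1,2$, the Tate cohomology group $\widehat H^0(\langle s_i\rangle,\Ord)$ is, as a representation of $\GL_n(K)$, a non-zero direct sum of copies of the space of mod $p$ automorphic forms on $G$ localized at $\fm_{\rhobar_i}$.
\end{thm0}

Thus the eigenspaces of $\rhobar_1$ and $\rhobar_2$ appear in the same family, along two different branches of its special fiber. The family lives over a space of Galois representations endowed with a $\Gal(\overline K/K)$-stable subspace of dimension $n$. On the $i$-th branch the representation is a direct sum and the subspace is $\rhobar_i$. Twisting the other summand gives a curve $\ell_i$ in that branch. Since $\rhobar_1$ and $\rhobar_2$ agree at $\wp$, the stable subspaces of $\rbar\oplus\rbar$ contain a projective line, which joins the closed points of $\ell_1$ and $\ell_2$. The second ingredient says that one can travel along this line.

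\begin{thm0}[Theorem \ref{thm:connect}]\label{thm:connectintro}
After Taylor--Wiles patching, any irreducible component of the family which contains $\ell_1$ also contains the projective line, and contains $\ell_2$.
\end{thm0}

This is where $\Omega$ is used. Without it, the endoscopic forms would make up irreducible components on their own. The monodromy at $\Omega$ confines the split Galois representations to the special fiber. If moreover $\Omega$ kills certain Selmer groups, then near each end of the line the family embeds into a hypersurface $ta=p^e$ of the same dimension, where $t=0$ is the split locus. Theorem \ref{thm:connectintro} follows from the geometry of such hypersurfaces. To conclude, we use the injective envelope of a constituent $\pi$ of $\Pi(U,\rhobar)$ to produce an element of the patched module whose support contains $\ell_1$, and does not contain $\ell_2$ unless $\pi$ occurs in $\Pi(U',\rhobar')$.\bigskip

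Several of the tools are borrowed. The idea that Smith theory transfers mod $p$ automorphic forms, and the Brauer homomorphism at unramified places, are due to Treumann and Venkatesh (\cite{TV16}). We combine them at $p$ with Emerton's ordinary parts (\cite{Em10}). Our inert places are analogues of the admissible primes of Bertolini--Darmon (\cite{BeD05}) and of the inert primes of \cite{LTXZZ}, and we handle Selmer groups as Mazur and Rubin do (\cite{MR07}). For deformations of a reducible residual representation we follow \cite{ANT20}. Resolving a deformation space by stable subspaces and patching over local lifting rings go back to Kisin (\cite{Ki09}). We patch with an ultrafilter as in \cite{Sc18}, and detect constituents by injective envelopes as in \cite{Pa13}.\bigskip

We close the introduction with notation. We write $G_L$ for the absolute Galois group of a field $L$ and $c\in G_{F^+}$ for a complex conjugation. For a finite place $u$ of $F^+$ we let $q_u$ be the cardinality of its residue field, we fix a place of $F$ above $u$ and write $F_u$ for the completion of $F$ there. Frobenius elements are geometric, the reciprocity map $\Art_u$ sends uniformizers to Frobenius elements, and the cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$. As $F=F^+(\zeta_p)$, the extension $F/F^+$ is unramified at all finite places and its quadratic character $\delta$ is $\varepsilon$ mod $p$. In particular $q_u\equiv1$ mod $p$ if $u\nmid p$ is split, and $q_w\equiv-1$ mod $p$ if $w$ is inert. We let $\mu=\langle\zeta\rangle$ be the group of roots of unity of $p$-power order in $F$, and $p^e$ its order. We have $\varepsilon(\Art_u(\zeta))=1$ for all $u$.\bigskip

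We set $\cO:=W(\F)$ and $E:=\cO[1/p]$. We enlarge $\F$ whenever convenient. This is harmless, because an irreducible representation over a finite extension of $\F$ is a sum of copies of one irreducible representation over $\F$. Finally $\cC(X,A)$ is the module of locally constant functions from $X$ to $A$.

\section{A deformation space with two branches}\label{sec:galois}

We choose the set $\Omega$ and prove Theorem \ref{thm:connectintro}. Automorphic forms play no role in this section.

\subsection{Preliminary material}\label{sec:prel}

We define the residual representation of dimension $2n$, two one-parameter deformations of it, and Taylor--Wiles places.\bigskip

We fix $\rhobar,\rhobar'$ as in Theorem \ref{thm:main}. Being automorphic, they are conjugate self-dual and unramified outside a finite set $S$ of split places (see Theorem \ref{thm:known}). We assume that $S$ contains the $p$-adic places, the places where $U$ or $U'$ is not maximal, and at least one place other than $\wp$.\bigskip

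Let $l>n$ be a prime which divides neither the orders of the images of $\rhobar,\rhobar'$ nor any $q_u(q_u-1)$ for $u\in S$. There is a character $\chi_0:G_F\rightarrow\F^\times$ of order $l$, unramified at the inert places, such that $\chi:=\chi_0/\chi_0^c$ is trivial at $\wp$ and non-trivial at the other places of $S$. Indeed, by Poitou--Tate duality one can prescribe $\chi_0$ above $S$, provided one allows ramification at a set of places which detects every non-trivial class in $F^\times/F^{\times l}$ with valuations divisible by $l$ outside $S$. By Chebotarev's theorem finitely many split places suffice. We set
\[\rhobar_1:=\rhobar,\qquad\rhobar_2:=\rhobar'\otimes\chi,\]
and add to $S$ the places where $\chi$ ramifies. We identify $\rhobar_1\vert_{G_K}$ and $\rhobar_2\vert_{G_K}$ with $\rbar$. For $u\in S$ we choose a Frobenius lift $\phi_u\in G_{F_u}$, with $\chi(\phi_u)\ne1$ if $u\ne\wp$, and let $\varpi_u$ be the corresponding uniformizer. Looking at $l$-parts, we get for $u\in S\setminus\{\wp\}$:
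\begin{equation}\label{eq:generic}
\parbox{0.82\textwidth}{there is only one way to choose $n$ of the $2n$ eigenvalues of $\phi_u$ on $\rhobar_1\oplus\rhobar_2$ so that their product is $\det\rhobar_1(\phi_u)$.}
\end{equation}
In particular $\rhobar_1(\phi_u)$ and $\rhobar_2(\phi_u)$ have no common eigenvalue. By Goursat's lemma and the assumptions on the images, the derived group of $(\rhobar_1\oplus\rhobar_2)(G_F)$ is $\Gamma:=\SL_n(k_1)\times\SL_n(k_2)$ for some subfields $k_j$ of $\F$. The group $\Gamma$ is perfect, so it lies in the image of $G_L$ for any abelian extension $L/F$.\bigskip

Let $\cG_m$ be the group of \cite[\S~2.1]{CHT08} and fix $\phi\in G_{F^+}\setminus G_F$. By \cite[Lemma 2.1.1]{CHT08}, extending a representation $\varrho$ of $G_F$ to a morphism $G_{F^+}\rightarrow\cG_m$ with multiplier $\nu$ amounts to giving a perfect bilinear form $\beta$ such that, for $g\in G_F$,
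\begin{equation}\label{eq:form}
\beta(\varrho(g)x,\varrho(\phi g\phi^{-1})y)=\nu(g)\beta(x,y),\qquad\beta(x,\varrho(\phi^2)y)=-\nu(\phi)\beta(y,x).
\end{equation}
As $n$ is odd, each $\rhobar_j$ extends with multiplier $\delta$. We let $\vrbar:G_{F^+}\rightarrow\cG_{2n}(\F)$ be the orthogonal direct sum of the two extensions. We have $\ad\vrbar=\fh\oplus W$ with
\[\fh:=\ad\rhobar_1\oplus\ad\rhobar_2,\qquad W:=\Hom(\rhobar_2,\rhobar_1)\oplus\Hom(\rhobar_1,\rhobar_2).\]
The two summands of $W$ are non-isomorphic irreducible $\Gamma$-modules exchanged by $c$, so $W$ is an irreducible $G_{F^+}$-module. Let $d:=\diag(1_n,-1_n)$. Then $(X,Y)\mapsto\mathrm{trace}(dXY)$ is a perfect, equivariant, \emph{alternating} pairing $W\times W\rightarrow\F(\delta)=\F(1)$. Hence the local Tate pairings on the groups $H^1(F^+_u,W)$ are symmetric.\bigskip

Let $U(1)$ be the norm one torus of $F/F^+$. Its class group of maximal level outside $\wp$ contains $\cO_K^\times$ modulo a finite group as a subgroup of finite index. So it has a continuous morphism $\psi$ to $\Zp$ which is non-trivial on $\cO_K^\times$. Through $x\mapsto x/x^c$ we also see $\psi$ as a morphism $G_F\rightarrow\Zp$, which is unramified outside $\wp$ and satisfies $\psi^c=-\psi$. We set $\Psi:=(1+T)^\psi:G_F\rightarrow\cO[[T]]^\times$ and define two deformations of $\vrbar$ over $\F[[T]]$:
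\[\varrho_1:=\rhobar_1\oplus(\rhobar_2\otimes\Psi),\qquad\varrho_2:=(\rhobar_1\otimes\Psi)\oplus\rhobar_2.\]
Thus $\rhobar_i$ is the untwisted summand of $\varrho_i$.

\begin{lem}\label{lem:TW}
Fix a finite set of places containing $S$. For all large $k$ there is a set $Q_k$ of split places, disjoint from it and of cardinality independent of $k$, such that:
\begin{enumerate}[label=(\roman*)]
\item for $v\in Q_k$ we have $q_v\equiv1$ mod $p^{2k}$, and the Frobenius at $v$ has $2n$ distinct eigenvalues in $\F$ on $\vrbar$;
\item the classes in $H^1(F^+,\fh(1))$ which are unramified outside $S$ and trivial at $Q_k$ form a space of dimension at most $2$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\fh(1)=\ad^0\rhobar_1(1)\oplus\ad^0\rhobar_2(1)\oplus\F^2$, and $H^1$ of $\fh(1)$ unramified outside $S$ is finite dimensional. So it is enough to kill classes one at a time, in each summand. Let $L/F^+$ be the extension cut out by $\vrbar$ and $\mu_{p^{2k}}$. Let $g_0\in G_{F(\mu_{p^{2k}})}$ have image in $\Gamma$ with distinct eigenvalues.

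We have $H^0(\Gamma,\ad^0\rhobar_j)=H^1(\Gamma,\ad^0\rhobar_j)=0$ by \cite{CPS75}. Thus a non-zero class $\xi$ with values in $\ad^0\rhobar_j(1)$ is non-zero on $G_L$, and $\xi(G_L)$ spans this irreducible module. As $g_0$ has non-zero coinvariants on it, $\xi(gg_0)$ is non-zero in these coinvariants for some $g\in G_L$. Any place with Frobenius close to $gg_0$ satisfies (i) and kills $\xi$. The same applies to a class in $H^1(F^+,\F)$ which is non-zero on $G_{F(\mu_{p^{2k}})}$, since $\Gamma$ is perfect. The remaining classes in $H^1(F^+,\F)$ factor through the cyclic group $\Gal(F(\mu_{p^{2k}})/F^+)$, and span at most a line.
\end{proof}

\subsection{Inert places and Selmer groups}\label{sec:selmer}

We choose the set $\Omega$ so that four Selmer groups of $W$ vanish (Proposition \ref{prop:selmer}).

\begin{definit}
An inert place $w$, with Frobenius lift $\phi_w\in G_{F^+_w}$, is \emph{admissible} if $1$ is a simple eigenvalue of both $\rhobar_1(\phi_w^2)$ and $\rhobar_2(\phi_w^2)$, and if the other $2n-2$ eigenvalues of $\vrbar(\phi_w^2)$ are pairwise distinct.
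\end{definit}

If $w$ is admissible, the invariants of $\phi_w^2$ in $W$ are the sum of two lines exchanged by $\phi_w$. They are therefore isomorphic to $\F\oplus\F(1)$, and their complement has no cohomology. So
\begin{equation}\label{eq:plane}
H^1(F^+_w,W)=H^1(F^+_w,\F)\oplus H^1(F^+_w,\F(1))=:H^1_{\ur}\oplus H^1_{\tv}
\end{equation}
is a hyperbolic plane. Its two isotropic lines are the unramified line $H^1_{\ur}$ and the \emph{transverse} line $H^1_{\tv}$.

\begin{lem}\label{lem:cheb}
There is an admissible place $w_0$ with $\mathrm{val}_p(q_{w_0}+1)=e$. Given at most four non-zero classes in $H^1(F^+,W)$, there are infinitely many admissible places $w$ with $\mathrm{val}_p(q_w+1)>e$ at which all these classes are non-zero.
\end{lem}
\begin{proof}
Write $\rhobar_j(cgc)=A_j\,{}^t\rhobar_j(g)^{-1}A_j^{-1}$ with $A_j$ symmetric. The matrix $A_j$ normalizes $\SL_n(k_j)$, hence lies in $\F^\times\GL_n(k_j)$. For $g\in G_F$ we have $\rhobar_j((gc)^2)=C_j\,{}^tC_j^{-1}$ with $C_j:=\rhobar_j(g)A_j$. We first choose $g$ so that $\varepsilon(gc)$ is any given element of $-(1+p^e\Zp)$. Without changing $\varepsilon(g)$, we can then multiply $(C_1,C_2)$ by any element of $\Gamma$. So we can make $C_j$ proportional to an antidiagonal matrix with arbitrary entries in $\F_p^\times$, except for the middle one, which adjusts the determinant. Then $C_j\,{}^tC_j^{-1}=\diag(\alpha_1,\alpha_2,\dots,1,\dots,\alpha_2^{-1},\alpha_1^{-1})$ with arbitrary $\alpha_m\in\F_p^\times$. As $p-3\geq2n-2$, we obtain an element $\phi=gc$ with the eigenvalues required for admissibility and with the prescribed value of $\varepsilon$. This gives $w_0$.

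Let $L/F^+$ be the extension cut out by $\vrbar$ and $\mu_{p^{e+1}}$. By the K\"unneth formula $H^0(\Gamma,W)=H^1(\Gamma,W)=0$. So each given class $\xi$ is non-zero on $G_L$, and $\xi(G_L)$ spans $W$. The $g\in G_L$ such that $\xi(g\phi)=\xi(g)+\xi(\phi)$ vanishes in the line $W/(\phi-1)W$ thus lie in one coset of a subgroup of index at least $p$. Four such cosets do not cover $G_L$, and we conclude by Chebotarev's theorem.
\end{proof}

We now define local conditions at $\wp$. For $i=1,2$ let $W_i$ be the off-diagonal part of $\ad\varrho_i$, a deformation of $W$ over $\F[[T]]$. As a $G_F$-module $W_i=W_i^+\oplus W_i^-$, where $W_i^+$ consists of the maps from the twisted summand to $\rhobar_i$. We have $W_i^\pm\vert_{G_K}\cong\ad\rbar\otimes\Psi^{\mp1}$. We define two subspaces of $H^1(K,W)$:
\[\cL_i:=H^1(K,W_i^+/T),\qquad\cL_i':=\text{image of }H^1(K,W_i^+)\oplus H^1(K,W_i^-)_{\mathrm{tors}}.\]
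Since $\End_{G_K}(\rbar)=\F$ and $\zeta_p\in K$, the spaces $H^0(K,\ad\rbar)$ and $H^2(K,\ad\rbar)$ are lines. As $\Psi\vert_{G_K}$ has infinite order mod $p$, we have $H^0(K,W_i^\pm)=0$, and both $H^2(K,W_i^+)$ and $H^1(K,W_i^-)_{\mathrm{tors}}$ are non-zero cyclic torsion modules. So $\cL_i'$ is the sum of a hyperplane of $\cL_i$ and of a line of $H^1(K,W_i^-/T)$. These are orthogonal, because the cup product lifts to a pairing with values in $\F[[T]]$. Therefore $\cL_i$ and $\cL_i'$ are Lagrangian and meet in codimension $1$. Moreover $\cL_1\cap\cL_2=0$, and $\dim\cL_1=n^2[K:\Qp]+2$ is even.\bigskip

We fix $w_0$ as in Lemma \ref{lem:cheb}. Let $\Omega\ni w_0$ be a finite set of admissible places, $\cL$ one of the four subspaces above and $?\in\{\ur,\tv\}$. We let $\Sel_\Omega(\cL,?)\subset H^1(F^+,W)$ be the space of classes which are unramified outside $S\cup\Omega$ and which lie in $\cL$ at $\wp$, in $H^1(F_u,\Hom(\rhobar_2,\rhobar_1))$ at $u\in S\setminus\{\wp\}$, in $H^1_?$ at $w_0$ and in $H^1_{\tv}$ at the other places of $\Omega$. All these local conditions are Lagrangian.

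\begin{prop}\label{prop:selmer}
There is a set $\Omega\ni w_0$ of admissible places, of even cardinality, such that $\mathrm{val}_p(q_w+1)>e$ for $w\in\Omega\setminus\{w_0\}$ and such that one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $\Sel_\Omega(\cL_i,\ur)=\Sel_\Omega(\cL_i',\tv)=0$ for $i=1,2$;
\item $\Sel_\Omega(\cL_i,\tv)=\Sel_\Omega(\cL_i',\ur)=0$ for $i=1,2$.
\end{enumerate}
\end{prop}
\begin{proof}
By \cite[Thm.~1.4]{MR07}, if two families of Lagrangian local conditions $(\cL_u)_u$, $(\cL'_u)_u$ are given, the dimensions of their Selmer groups differ mod $2$ by $\sum_u\dim\cL_u/(\cL_u\cap\cL'_u)$. So the four groups in (a) have dimensions of the same parity, and those in (b) have the other parity. Start with $\Omega=\{w_0\}$ and consider the four groups of odd dimension.

Let $w\notin\Omega$ be admissible. By Poitou--Tate duality, the Selmer group relaxed at $w$ has image in (\ref{eq:plane}) one of the two isotropic lines. Hence adding $w$ to $\Omega$ lowers the dimension of a Selmer group by $1$ if one of its classes is non-zero at $w$, and raises it by $1$ otherwise. By Lemma \ref{lem:cheb} we can choose $w$ so that it lowers all those of our four dimensions which are non-zero. As they have the same parity, their maximum drops by $1$. After an odd number of steps they all vanish.
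\end{proof}

We fix such a set $\Omega$, and sets $Q_k$ as in Lemma \ref{lem:TW} disjoint from $S\cup\Omega$. We will see in \S~\ref{sec:main} that case (b) does not occur.

\subsection{The flag scheme and its split locus}\label{sec:flag}

We define the deformation space and compute the ideal of the locus of direct sums (Proposition \ref{prop:J}).\bigskip

Let $Q$ be $\emptyset$ or $Q_k$, and let $\Delta_Q$ be the quotient of $\prod_{v\in Q}(\cO_{F_v}^\times)^{2n}$ by $p^k$-th powers. We let $R_Q$ be the universal $\cO[[T]]$-algebra for the deformations $\varrho$ of $\vrbar$ with multiplier $\varepsilon^{1-2n}$, unramified outside $S\cup\Omega\cup Q$, such that:
\begin{enumerate}[label=(\roman*)]
\item for $u\in S\setminus\{\wp\}$ there is a $G_{F_u}$-stable direct summand $r_{1,u}$ lifting $\rhobar_1$ (we write $r_{2,u}$ for the quotient);
\item for $v\in Q$ the $2n$ characters whose sum is $\varrho\vert_{G_{F_v}}$ have order dividing $p^k$ on inertia.
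\end{enumerate}
This ring exists since $H^0(F^+,\ad\vrbar)=0$. Condition (i) is closed, and $r_{1,u}$ is unique, because $\Hom_{G_{F_u}}(\rhobar_1,\rhobar_2)=0$. By (ii) $R_Q$ is an $\cO[\Delta_Q]$-algebra, and $R_Q/\fa R_Q=R_\emptyset$ where $\fa$ is the augmentation ideal.\bigskip

Conjugation by $d$ defines an involution $\iota$ of $R_Q$. We call \emph{even} and \emph{odd} the elements on which it acts by $1$ and $-1$. The ring $R_Q^+$ of even elements contains the image of $\Delta_Q$, and $R_Q$ is finite over it. It is topologically generated over $\cO[[T]]$ by the coefficients of the characteristic polynomials of elements of $G_F$: this is \cite[Prop.~3.2(1)]{ANT20}, whose proof is group theoretic and does not use that the ramified places are split. Since $p$ is odd, we can represent the universal deformation by a lift $\varrho$ such that $\iota(\varrho)=d\varrho d^{-1}$. Its diagonal blocks are then even and its off-diagonal blocks are odd.\bigskip

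We fix an open subgroup $Z$ of $\cO_K^\times$, to be specified in \S~\ref{sec:main}. We let $\cY_Q$ be the projective $R_Q$-scheme of $G_K$-stable direct summands $r_{1,\wp}$ of $\varrho$ of rank $n$ such that
\begin{equation}\label{eq:Z}
\det(r_{1,\wp})\,\varepsilon^{n(n-1)/2}\text{ is trivial on }\Art_\wp(Z).
\end{equation}
We write $r_{2,\wp}$ for the quotient. The closed fiber of $\cY_Q$ contains the projective line $\PP^1$ of subspaces $\rbar\otimes(\text{line})$ of $\rbar\otimes\F^2$. It is open and closed in that fiber, whose tangent spaces at points of $\PP^1$ have dimension $\dim\End_{G_K}(\rbar)=1$. We let $o_i\in\PP^1$ be the subspace $\rhobar_i$. The pair $(\varrho_i,\rhobar_i)$ is an $\F[[T]]$-point of $\cY_Q$ through $o_i$. We let $\ell_i$ be its generic point and $\fp_i$ the image of $\ell_i$ in $\Spec R_Q^+$.

\begin{lem}\label{lem:fiber}
The map $\cY_Q\rightarrow\Spec R_Q^+$ is proper, and $\ell_i$ is the only point above $\fp_i$.
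\end{lem}
\begin{proof}
The involution $\iota$ permutes transitively the primes of $R_Q$ above $\fp_i$, and fixes the one defined by $\varrho_i$. Over an extension of $\F((T))$, a $G_K$-stable subspace of $\rbar\oplus(\rbar\otimes\Psi)$ is the sum of its intersections with the two summands. By (\ref{eq:Z}) the second intersection is zero.
\end{proof}

We define two regular functions on $\cY_Q$:
\[\sigma_1:=\prod_{u\in S}\det r_{2,u}(\Art_u\zeta),\qquad\sigma_2:=\det r_{1,\wp}(\Art_\wp\zeta)\prod_{u\in S\setminus\{\wp\}}\det r_{2,u}(\Art_u\zeta).\]

We now write down the Steinberg condition at $w\in\Omega$. Let $\beta$ be the form (\ref{eq:form}) attached to $\varrho$ and $\phi_w$. Let $\tau_w$ be an element of the inertia group which generates its maximal pro-$p$ quotient. By Hensel's lemma $R_Q^{2n}=\cV_w\oplus\cV_w'$, where both summands are stable under $\varrho(\phi_w^2)$ and $\cV_w$, of rank $2$, lifts the $1$-eigenspace. For $j=1,2$ lift a $1$-eigenvector of $\rhobar_j(\phi_w^2)$ to the $j$-th block of $\cO^{2n}$ and let $e_j$ be its projection to $\cV_w$. Set
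\[y_w:=\beta(e_1,e_2)-\beta(e_2,e_1),\qquad x_w:=\text{the coordinate of }\varrho(\tau_w)e_2\text{ along }e_1.\]
Both elements are odd. Modulo the maximal ideal, $\beta\vert_{\cV_w}$ is symmetric and non-degenerate, and $e_1,e_2$ are orthogonal. So the equation $\beta(x,x)=0$ has two solutions $e_\pm=e_1+\lambda_\pm e_2$, where $\lambda_+$, $\lambda_-$, $\lambda_+-\lambda_-$ and $\beta(e_\pm,e_\mp)$ are units. Let $Y_\pm$ be the endomorphism of $R_Q^{2n}$ which is zero on $\cV'_w$ and has matrix $\smat{-\lambda_\pm&1\\-\lambda_\pm^2&\lambda_\pm}$ on $\cV_w$. Its image and its kernel on $\cV_w$ are spanned by $e_\pm$. We let $I_{w,\pm}$ be the ideal generated by
\begin{equation}\label{eq:steinberg}
\beta(e_\mp,e_\pm)+q_w\beta(e_\pm,e_\mp)\quad\text{and the entries of}\quad\varrho(\tau_w)-1-x_wY_\pm.
\end{equation}
The involution $\iota$ exchanges $I_{w,+}$ and $I_{w,-}$. For $\epsilon\in\{\pm\}^\Omega$ we set $I_\epsilon:=\sum_wI_{w,\epsilon_w}$.

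\begin{prop}\label{prop:J}
Let $i\in\{1,2\}$ and $\epsilon\in\{\pm\}^\Omega$. Let $A'$ be the completed local ring of $\cY_Q$ at $o_i$, let $A:=A'/I_\epsilon A'$, and let $J\subset A$ be the ideal generated by the odd elements of $A'$. We see $\ell_i$ as a prime ideal of $A$.
\begin{enumerate}[label=(\roman*)]
\item The elements $p^e$ and $\sigma_i-1$ belong to $J$.
\item In case (a) of Proposition \ref{prop:selmer}, we have $J=(t,\sigma_i-1)$ for some $t\in A$. Moreover there is an integer $N$ independent of $Q$ such that $T^NJ\subset p^eA+\ell_iJ$. In particular $JA_{\ell_i}=p^eA_{\ell_i}$.
\item In case (b), we have $JA_{\ell_i}=(\sigma_i-1)A_{\ell_i}$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $J'\subset A'$ be the ideal generated by the odd elements. Its even elements lie in $J'^2$. Over $A'/J'$ the representation $\varrho$ is an orthogonal direct sum $\rho_1\oplus\rho_2$, and $r_{1,\wp}=\rho_i$.\bigskip

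\textbf{Step 1}: We find relations in $A$.\\
We have $\beta(e_+,e_-)-\beta(e_-,e_+)=(\lambda_--\lambda_+)y_w$. So by (\ref{eq:steinberg}) $y_w$ is a unit multiple of $q_w+1$ in $A$. Hence
\begin{equation}\label{eq:y}
y_{w_0}A=p^eA\subset J\qquad\text{and}\qquad y_w\in p^{e+1}A\subset pJ\ \text{ for }w\ne w_0.
\end{equation}
We now apply the global reciprocity law to the character $\det\rho_2$ and to $\zeta\in F^\times$. The places in $Q$ do not contribute, as $\zeta$ is a $p^k$-th power there. The two places of $F$ above $u\in S$ give the same contribution, because $\det\rho_2$ is conjugate self-dual up to a power of $\varepsilon$ and $\zeta^c=\zeta^{-1}$. At $w\in\Omega$, $\Art_w(\zeta)$ acts as $\tau_w^{m_w}$ with $\mathrm{val}_p(m_w)=\mathrm{val}_p(q_w+1)-e$. Let $D_w\in A'$ be the determinant of the second diagonal block of $\varrho(\tau_w)$. We obtain that the even element $\sigma_i^2\prod_wD_w^{m_w}-1$ lies in $J'$, hence in $J'^2$.

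In $A$ we have $D_w=1+(\text{unit})x_w$, since the second diagonal block of $Y_\pm$ has trace a unit. Also $m_w$ is a unit if $w=w_0$ and is divisible by $p$ otherwise. As $\sigma_i+1$ is a unit, we deduce
\begin{equation}\label{eq:x}
\sigma_i-1\equiv(\text{unit})\,x_{w_0}\pmod{pJ+J^2}.
\end{equation}
This proves (i).\bigskip

\textbf{Step 2}: We find generators.\\
The $\F[[T]]$-module $J'/\ell_iJ'$ does not depend on $Q$, as $\fa$ is generated by even elements of $\ell_i$. For $\Lambda\in\{\F,\F[[T]]\}$, the module $\Hom(J'/\ell_iJ',\Lambda)$ consists of the odd first order deformations of the pair $(\varrho_i,\rhobar_i)\otimes\Lambda$. So there is an exact sequence
\[0\longrightarrow H^0(K,W_i^-\otimes\Lambda)\longrightarrow\Hom(J'/\ell_iJ',\Lambda)\longrightarrow H^1(F^+,W_i\otimes\Lambda),\]
where the first term moves the subspace alone. A class in the image is unramified outside $S\cup\Omega$. Its component in $H^1(K,W_i^-\otimes\Lambda)$ vanishes, and so does its lower left block at $u\in S\setminus\{\wp\}$.

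At $w\in\Omega$ the character $\Psi$ is trivial, so (\ref{eq:plane}) holds over $\Lambda$. For a cocycle $\xi$, the variation of $x_w$ is an entry of $\xi(\tau_w)$. The variation of $y_w$ is that of the alternating part of $\beta\vert_{\cV_w}$, which up to a unit is the component of $\xi(\phi_w)$ in the $\phi_w$-invariant line. Thus a deformation kills $x_w$ if and only if its class is unramified at $w$, and kills $y_w$ if and only if its class is transverse at $w$.

Take $\Lambda=\F$ and assume $\Sel_\Omega(\cL_i,\ur)=0$. The linear forms on $J'/\fm_{A'}J'$ which kill $x_{w_0}$ and the $y_w$ for $w\ne w_0$ then lie in the line $H^0(K,\ad\rbar)$. So $J'$ is generated by these elements and one more element $t$. By (\ref{eq:y}), (\ref{eq:x}) and Nakayama's lemma, $J=(t,\sigma_i-1)$.

Take $\Lambda=\F[[T]]$ and assume $\Sel_\Omega(\cL_i',\tv)=0$. We claim that the quotient of $J'/\ell_iJ'$ by all the $y_w$ is torsion. If not, we get a non-zero class $\xi$ as above which is transverse at all $w\in\Omega$. As $H^0(F^+,W)=0$, the module of classes unramified outside $S\cup\Omega$ is free over $\F[[T]]$. So $\xi=T^m\xi'$, where $\xi'$ has non-zero image in $H^1(F^+,W)$. The local conditions away from $\wp$ are saturated, by (\ref{eq:generic}) and (\ref{eq:plane}), so $\xi'$ satisfies them. Its component in $H^1(K,W_i^-)$ is torsion. Hence $\xi'$ reduces to a non-zero element of $\Sel_\Omega(\cL_i',\tv)$, a contradiction. With (\ref{eq:y}) this finishes the proof of (ii).

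In case (b), the same argument shows that $J'A'_{\ell_i}$ is generated by $x_{w_0}$ and the $y_w$ for $w\ne w_0$. As $pJ+J^2\subset\ell_iJ$, (iii) follows from (\ref{eq:y}) and (\ref{eq:x}).
\end{proof}

\subsection{Patched flag schemes}\label{sec:patched}

We bound the local types, pass to the limit over the $Q_k$, and show that the two branches are then connected (Theorem \ref{thm:connect}).\bigskip

For $j=1,2$ and $u\in S$ we fix a finite set of $n$-dimensional inertial types for $F_u$ whose determinant is trivial on $\Art_u(\mu)$. We let $B_{j,u}$ be the reduced and $p$-torsion free quotient of the lifting ring of $\rhobar_j\vert_{G_{F_u}}$ which parametrizes the lifts of one of these types that are moreover, if $u\mid p$, potentially semi-stable with Hodge--Tate weights $(j-1)n,\dots,jn-1$. These conditions are stable under change of basis and unramified twists. We assume that all $B_{j,u}$ are non-zero and let $B$ be their completed tensor product over $\cO$. By \cite[Thm.~3.3.4]{Ki08} and \cite[Thm.~2.1.6]{Ge11},
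\begin{equation}\label{eq:dimB}
\dim B=1+\kappa+n(n-1)[F^+:\Q],\qquad\text{where }\kappa:=2n^2\vert S\vert.
\end{equation}

Let $R^\square$ be the lifting ring of the $G_K$-representation $\rbar\oplus\rbar$ over $\cO[[T]]$. Consider the projective $R^\square$-scheme of stable direct summands $r_{1,\wp}$ of rank $n$ satisfying (\ref{eq:Z}), and its connected component with closed fiber $\PP^1$. On the infinitesimal neighbourhoods of $\PP^1$, the representations $r_{1,\wp}$ and $r_{2,\wp}\otimes\Psi^{-1}$ are Zariski-locally lifts of $\rbar$. As $\End_{G_K}(\rbar)=\F$, they define morphisms from the universal deformation ring of $\rbar$ which do not depend on the local bases. By the theorem on formal functions these morphisms take values in the global functions of the component. So it makes sense to require that $r_{1,\wp}$ and $r_{2,\wp}\otimes\Psi^{-1}$ factor through $B_{1,\wp}$ and $B_{2,\wp}$. We let $\cY^{\mathrm{loc}}$ be the closed subscheme defined by these conditions on that component, and by no condition on the other components.\bigskip

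We let $R_Q^B$ be the largest quotient of $R_Q$ such that: the $r_{j,u}$ for $u\ne\wp$ factor through $B_{j,u}$, the ideal $\prod_\epsilon I_\epsilon$ is zero, and the ideal of $R^\square$ defining the scheme theoretic image of $\cY^{\mathrm{loc}}$ is zero. It inherits the involution $\iota$. We set $\cY_Q^B:=\cY^{\mathrm{loc}}\times_{R^\square}R_Q^B$. It is a closed subscheme of $\cY_Q$ which contains $\PP^1$, $\ell_1$ and $\ell_2$, and $\sigma_1=\sigma_2=1$ on its connected component containing $\PP^1$.\bigskip

We fix a non-principal ultrafilter on the integers $k$. Let $(A_k)_k$ be complete noetherian local $\cO$-algebras with residue field $\F$ and bounded embedding dimension. Their \emph{limit} is the inverse limit over $m$ of the ultraproducts of the finite rings $A_k/\fm_{A_k}^m$. It is a complete noetherian local quotient of $\prod_kA_k$. The same construction applies to modules with a bounded number of generators. We let $R_\infty$ be the limit of the $R^B_{Q_k}$. These rings are equivariant quotients of one power series ring with a linear involution, so $R_\infty^+$ is the limit of the $(R^B_{Q_k})^+$. We set
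\[\cY_\infty:=\cY^{\mathrm{loc}}\times_{R^\square}R_\infty,\qquad b:=2n\vert Q_k\vert.\]
The map $\cY_\infty\rightarrow\Spec R_\infty^+$ is proper and surjective, and Lemma \ref{lem:fiber} holds for it.

\begin{thm}\label{thm:connect}
Assume that case (a) of Proposition \ref{prop:selmer} holds. Let $\cZ$ be an irreducible closed subset of $\Spec R_\infty^+$ of dimension at least $b+2$, with generic point of characteristic $0$. If $\cZ$ contains $\fp_1$, then it contains $\fp_2$.
\end{thm}

We need a lemma of commutative algebra.

\begin{lem}\label{lem:hyper}
Let $C:=B[[T,X_1,\dots,X_g]]$, $a\in C[[t]]$ and $D:=C[[t]]/(p^e-ta)$. Let $\ell$ be the prime ideal $(\fm_B,X_1,\dots,X_g,t)$.
\begin{enumerate}[label=(\roman*)]
\item Every irreducible component of $\Spec D$ contains $\ell$.
\item If $a\notin\ell$, every irreducible component of $\Spec D$ contains $\Spec D/\fm_BD$.
\end{enumerate}
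\end{lem}
\begin{proof}
Each irreducible component of $\Spec D$ is the image of an irreducible component of $\Spec D\otimes_BB'$, where $B'$ is the normalization of the quotient of $B$ by a minimal prime. So we may assume that $B$ is a complete normal local domain of characteristic $0$.

Let $\mathfrak q\subset C[[t]]$ be minimal over $p^e-ta$. It has height $1$, so a prime $\mathfrak q'$ minimal over $(\mathfrak q,t)$ has height at most $2$. As $\mathfrak q'$ contains $(p,t)$, it is minimal over $(p,t)$. It is therefore generated by $t$ and by a prime ideal of $B$, and so $\mathfrak q\subset\mathfrak q'\subset\ell$. This proves (i).

If $a\notin\ell$, then by Weierstrass division the completion of $D_\ell$ is isomorphic to the completion of $C_{\ell\cap C}$. The latter is a domain, as $C$ is normal and excellent. So only one irreducible component contains $\ell$. By (i) $\Spec D$ is irreducible, which gives (ii).
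\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:connect}]
Let $\widetilde\cZ\subset\cY_\infty$ be an integral closed subscheme with image $\cZ$. One of the ideals $I_\epsilon$ vanishes on it. By Lemma \ref{lem:fiber} it contains $\ell_1$, hence $o_1$.\bigskip

\textbf{Step 1}: We embed the completions at $o_1$ and $o_2$ into hypersurfaces.\\
Fix $i\in\{1,2\}$. Let $A_k$ be the completed local ring of $\cY^B_{Q_k}$ at $o_i$, modulo $I_\epsilon$. Let $A_k^\square$ be the power series ring in $\kappa$ variables over $A_k$ which parametrizes bases of all the $r_{j,u}$ lifting the given residual bases. The constant bases lift $\ell_i$ to an $\F[[T]]$-point of $A_k^\square$, still written $\ell_i$. Twist by $\Psi^{-1}$ those $r_{j,u}$ which specialize at $\ell_i$ to the twisted summand. We get a morphism $B\rightarrow A_k^\square$ which sends $\fm_B$ into $\ell_i$.

Since $\sigma_i=1$ in $A_k$, Proposition \ref{prop:J} gives $JA_k=tA_k\ni p^e$. Over $A_k/t$ the representation $\varrho$ is a direct sum, $r_{1,\wp}$ is one of the summands, and $\varrho$ is unramified at $\Omega$ by (\ref{eq:steinberg}). So the tangent space of $A_k^\square/(t,T,\fm_B)$ has dimension at most
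\[\dim H+\sum_{u\in S}\dim H^0(F_u,\fh),\]
where $H\subset H^1(F^+,\fh)$ consists of the classes which are trivial at $S$ and unramified outside $S\cup Q_k$. We apply the Greenberg--Wiles formula. The dual Selmer group has dimension at most $2$ by Lemma \ref{lem:TW}. We have $H^0(F^+,\fh)=0$ and $\dim H^0(F^+,\fh(1))=2$. Each place of $Q_k$ contributes $2n$ and each infinite place contributes $-n(n-1)$. So the above sum is at most $g:=b-n(n-1)[F^+:\Q]$.

We thus have a surjection $B[[T,X_1,\dots,X_g,t]]\twoheadrightarrow A_k^\square$. Subtracting power series in $T$, we may assume that the $X_j$ map into $\ell_i$. Passing to the limit, we obtain a surjection
\[D_i:=B[[T,X_1,\dots,X_g,t]]/(p^e-ta_i)\twoheadrightarrow A_\infty^\square\]
under which $\ell_i$ corresponds to the ideal $\ell$ of Lemma \ref{lem:hyper}. Here $A_\infty^\square$ is a power series ring in $\kappa$ variables over the completed local ring of $\cY_\infty$ at $o_i$, modulo $I_\epsilon$. By (\ref{eq:dimB}) we have $\dim D_i=b+2+\kappa$.

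Suppose that $o_i\in\widetilde\cZ$. By the dimension formula, the local ring of $\widetilde\cZ$ at $o_i$ has dimension at least $b+2$. Therefore
\begin{equation}\label{eq:component}
\parbox{0.82\textwidth}{if $o_i\in\widetilde\cZ$, the inverse image of $\widetilde\cZ$ in $\Spec A_\infty^\square$ contains an irreducible component of $\Spec D_i$.}
\end{equation}

\textbf{Step 2}: We prove that $\widetilde\cZ$ contains $\PP^1$.\\
Take $i=1$. By (ii) of Proposition \ref{prop:J} there is a relation $T^Nt=p^ea'+ta''$ in $A_\infty^\square$ with $a''\in\ell_1$. So $(T^N-a_1a'-a'')t=0$. If $a_1$ were in $\ell_1$, then $t$, hence $p^e$, would vanish in the localization at $\ell_1$. This is impossible, since $\widetilde\cZ$ contains $\ell_1$ and has generic point of characteristic $0$. So (ii) of Lemma \ref{lem:hyper} applies, and by (\ref{eq:component}) the inverse image of $\widetilde\cZ$ contains $\Spec A_\infty^\square/\fm_BA_\infty^\square$.

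On the formal germ of $\PP^1$ at $o_1$ we have $T=0$, and all the $r_{j,u}$ are constant in suitable bases. So this germ lifts to $\Spec A_\infty^\square/\fm_BA_\infty^\square$. Hence $\widetilde\cZ$ contains the generic point of $\PP^1$, and thus all of $\PP^1$.\bigskip

\textbf{Step 3}: We conclude.\\
By Step 2, $\widetilde\cZ$ contains $o_2$. By (\ref{eq:component}) and (i) of Lemma \ref{lem:hyper} it contains $\ell_2$. So $\cZ$ contains $\fp_2$.
\end{proof}

\section{Automorphic forms and locality}\label{sec:auto}

We relate the ordinary forms in $2n$ variables to the schemes $\cY_Q$ and to the two Hecke eigenspaces, and we prove Theorem \ref{thm:main}.

\subsection{The global setting}\label{sec:global}

We describe automorphic forms by hermitian lattices and recall what we need on their Galois representations.\bigskip

Let $m\geq1$ and let $\Omega'$ be a finite set of inert places. We let $X_m(\Omega')$ be the set of isomorphism classes of positive definite hermitian $\cO_F[1/S]$-lattices $L$ of rank $m$, with $L\subset L^\vee$ and $L^\vee/L\cong\prod_{w\in\Omega'}\cO_F/w$, endowed with a basis of $L\otimes_{\cO_F}F_u$ for each $u\in S$. By the Hasse principle this set is non-empty if and only if $\vert\Omega'\vert$ is even, and the lattices then form a single genus. In that case $X_m(\Omega')$ is the adelic double quotient of a compact unitary group, with infinite level at $S$. It is a profinite set with a right action of $\prod_{u\in S}\GL_m(F_u)$, and the stabilizers are discrete. We write $X_n:=X_n(\emptyset)$, which is the double quotient for $G$.\bigskip

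At a split place $u\notin S$ we have the usual Hecke operators $T_u^{(j)}$ and the Hecke polynomial $\sum_j(-1)^jq_u^{j(j-1)/2}T_u^{(j)}X^{m-j}$. The maximal ideal attached to a mod $p$ Galois representation is the one modulo which this is the characteristic polynomial of Frobenius for almost all $u$.

\begin{thm}\label{thm:known}
Let $\pi$ be an automorphic representation of the unitary group of $X_m(\Omega')$, with coefficients in $\Qpbar$, which is trivial at infinity and has a non-zero vector fixed by the stabilizer of $L$ at each inert place. There is a semi-simple representation $\rho_\pi:G_F\rightarrow\GL_m(\Qpbar)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item It extends to $\cG_m(\Qpbar)$ with multiplier $\varepsilon^{1-m}\delta^m$, and it is unramified at the inert places outside $\Omega'$.
\item It is potentially semi-stable with Hodge--Tate weights $0,\dots,m-1$ at the $p$-adic places. At each split place $u$, its Weil--Deligne representation and the Langlands parameter of $\pi_u\otimes\vert\det\vert^{(1-m)/2}$ have the same semi-simplification as representations of the Weil group.
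\item Let $w\in\Omega'$, and let $\alpha_j$, $1\leq j\leq(m-1)/2$, be the parameters of an unramified principal series of which $\pi_w$ is a subquotient. The inertia at $w$ acts unipotently. The eigenvalues of $\rho_\pi(\phi_w^2)$ are the $q_w^{m-1}\alpha_j^{\pm1}$, together with $q_w^{m-1}$ if $m$ is odd, and with $q_w^m,q_w^{m-2}$ if $m$ is even.
\end{enumerate}
\end{thm}

This is known. It combines base change for unitary groups (\cite{La11}, \cite{Mo15}, \cite{KMSW}; see \cite[App.~C]{LTXZZ} for the places in $\Omega'$) with the existence and local-global compatibility of Galois representations for $\GL_m$ (see \cite{Ca14} and its references) and with \cite{BC11} for the sign. We only use the extension in (i) when $\rho_\pi$ lifts $\rhobar_1$, $\rhobar_2$ or their sum.\bigskip

We write $\fm_j:=\fm_{\rhobar_j}$ and $\cA_j:=\cC(X_n,\F)_{\fm_j}$. By Theorem \ref{thm:known} and Chebotarev's theorem, this localization does not change if one omits finitely many Hecke operators. The center $F_u^\times$ for $u\in S$ acts on $\cA_j[\fm_j]$ by $\det\rhobar_j\circ\Art_u$, since the central operators $T_v^{(n)}$ generate a dense subgroup of the class group of $U(1)$. Hence it acts on $\cA_j$ with that generalized eigencharacter.

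\begin{lem}\label{lem:special}
Let $\Omega'\subset\Omega$ have even cardinality. There is an isomorphism $\cC(X_n(\Omega'),\F)_{\fm_j}\cong\cA_j$ which commutes with $\prod_{u\in S}\GL_n(F_u)$ and with the Hecke operators.
\end{lem}
\begin{proof}
As $n$ is odd, the hermitian form for $\Omega'$ is a scalar multiple of the standard one. So $X_n(\Omega')$ is a double quotient for $G$. Its level at $w\in\Omega'$ is the special maximal compact subgroup which is not hyperspecial. We change the level one place at a time. There are trace maps in both directions between the $\cO$-valued forms for the two special levels at $w$. An unramified principal series has a line of invariants for each level. On these lines both composite maps are the multiplication by
\[q_w^{(n^2-1)/4}\prod_j(\alpha_j+\alpha_j^{-1}+q_w+q_w^{-1}),\]
see \cite[App.~B.4]{LTXZZ}. For the representations which contribute to the localization, we have $\alpha_j\not\equiv1$ by (iii) of Theorem \ref{thm:known} and because $w$ is admissible. As $q_w\equiv-1$, this scalar is a unit. So the trace maps become isomorphisms after localization.
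\end{proof}

Finally we adapt the levels to $\rhobar_1,\rhobar_2$. After conjugation we may see $U$ and $U'$ as open subgroups of $\prod_{u\in S\setminus\{\wp\}}\GL_n(\cO_{F_u})$. We may also assume that they contain the scalars $\mu$ at each of these places, as the latter act trivially on the eigenspaces. We set $U_1:=U$ and let $U_2$ be the kernel of $\chi\circ\det$ on $U'$. The group $U'$ is generated by $U_2$ and by central elements of $l$-power order, which act trivially on $\cC(X_n,\F)_{\fm_{\rhobar'}}$. So multiplication by $\chi_0\circ\det$ is a $\GL_n(K)$-equivariant isomorphism $\cC(X_n,\F)_{\fm_{\rhobar'}}^{U'}\cong\cA_2^{U_2}$. The Hecke algebra acts on a finitely generated subrepresentation of $\cA_j$ through a finite local ring, so a d\'evissage gives
\begin{equation}\label{eq:JH}
\JH(\Pi(U,\rhobar))=\JH(\cA_1^{U_1})=\JH(\cA_1^{U_1}[\fm_1]),\qquad\JH(\Pi(U',\rhobar'))=\JH(\cA_2^{U_2}).
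\end{equation}

\subsection{Ordinary parts}\label{sec:ord}

We define the modules $\Ord_Q$ and attach points of $\cY_Q$ to their eigenforms.\bigskip

Let $P=MN$ be the product over $u\in S$ of the upper parabolic subgroups of type $(n,n)$ of $\GL_{2n}(F_u)$. Let $M_0,N_0$ be the subgroups of integral points and $z_u:=\diag(\varpi_u1_n,1_n)\in M$. We let $\GL_n(K)$, hence $Z$, embed into $M$ as the first block at $\wp$. We set
\[\bX:=X_{2n}(\Omega)\times\Zp.\]
The group $P$ acts on $\bX$. On the second factor $N$ acts trivially and $m\in M$ acts by $y\mapsto y-\psi(\det m_{2,\wp})$, where $m_{2,\wp}$ is the second block at $\wp$. We let $1+T$ act on functions by the translation $y\mapsto y+1$. An element $m\in M$ such that $mN_0m^{-1}\subset N_0$ acts on $\cC(\bX/N_0,\cO)$ by
\[([m]f)(x):=\sum_{\nu\in N_0/mN_0m^{-1}}f(x\nu m).\]
The module $\cC(\bX/N_0,\cO)$ is a union of finite $\cO$-modules stable under $T$, the $[z_u]$ and the Hecke operators. Let $\fn$ be the maximal ideal generated by $T$, $\fm_{\rhobar_1\oplus\rhobar_2}$ and the $[z_u]-\det\rhobar_1(\phi_u)$ for $u\in S$. We define the direct summand
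\[\Ord=\Ord_\emptyset:=\cC(\bX/N_0,\cO)_\fn.\]
The $[z_u]$ are invertible on $\Ord$, so the operators $[m]$ extend to a smooth action of $M$. We use two standard properties of ordinary parts (see \cite{Em10} and \cite[\S~4]{BD20}). The ordinary part of an admissible representation is admissible. In characteristic $0$ it embeds $M$-equivariantly into the Jacquet module twisted by the inverse of the modulus character.\bigskip

For $Q=Q_k$ we define $\Ord_Q$ in the same way, with two changes. The level at $Q$ is the kernel of the map from the Iwahori subgroup to $\Delta_Q$, and we also localize the Iwahori--Hecke operators at the ordered eigenvalues of Frobenius. By the usual local computation (see \cite[\S~5]{KT17}, which applies since $p>2n$) we have $\Ord_Q^{\Delta_Q}\cong\Ord$, compatibly with all actions. Moreover on an eigenform $\Delta_Q$ acts by the inertial characters of its Galois representation.\bigskip

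Let $\widetilde s_1\in M$ be the central element which is $\diag(1_n,\zeta1_n)$ at all $u\in S$. Let $\widetilde s_2$ be the one which is $\diag(\zeta1_n,1_n)$ at $\wp$ and $\diag(1_n,\zeta1_n)$ elsewhere. The elements $s_i:=\widetilde s_i^{\,p^{e-1}}$ have order $p$.

\begin{prop}\label{prop:classical}
The action of $T$ and of the Hecke operators on $\Ord_Q$ extends to a continuous action of $R_Q^+$, compatible with $\Delta_Q$, which is semi-simple on $\Ord_Q\otimes\Qpbar$. Let $f\in\Ord_Q^Z\otimes\Qpbar$ be an eigenvector for $R_Q^+$, $\widetilde s_1$ and $\widetilde s_2$.
\begin{enumerate}[label=(\roman*)]
\item There is a $\Qpbar$-point of $\cY_Q$ above the eigenvalue of $f$, at which some $I_\epsilon$ vanishes and $\sigma_i$ is the eigenvalue of $\widetilde s_i$ for $i=1,2$. We call such points \emph{classical}.
\item Let $H\subset M_0$ be an open subgroup containing $Z$ and, at each $u\in S$, the scalars $\mu\times\mu$. There is a choice of $B$ as in \S~\ref{sec:patched}, depending only on $H$, such that this point lies in $\cY_Q^B$ whenever $f$ is fixed by $H$.
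\end{enumerate}
\end{prop}
\begin{proof}
The space $\Ord_Q\otimes\Qpbar$ is a direct sum of pieces indexed by an automorphic representation $\pi$ and by the root of unity through which $1+T$ acts. Fix such a piece. The extension of $\rho_\pi$ to $\cG_{2n}$ is conjugate to an integral one (\cite[Lemma 2.1.5]{CHT08}). In the reduction, an irreducible subrepresentation is conjugate self-dual and occurs only once as a constituent, so it is non-degenerate for $\beta$. The reduction is therefore an orthogonal direct sum, and after conjugation $\rho_\pi$ is a lift of $\vrbar$.

Let $u\in S$. An irreducible subquotient of the ordinary part of $\pi_u$ splits the semi-simplified Weil--Deligne representation of $\rho_\pi$ as $\mathrm W_1\oplus\mathrm W_2$, with $\mathrm W_j$ of dimension $n$. The character $\det\mathrm W_j$ is the central character of the $j$-th block times an integral power of the norm, the exponent being $-n(n-1)/2$ for $j=1$.

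If $u\nmid p$, then $\rho_\pi\vert_{G_{F_u}}$ is the direct sum of lifts $r_{1,u}$, $r_{2,u}$ of $\rhobar_1$, $\rhobar_2$, since $W$ has no cohomology at $u$. By (\ref{eq:generic}) and the definition of $\fn$, $r_{j,u}$ corresponds to $\mathrm W_j$.

If $u\mid p$, the fact that $[z_u]$ acts by a unit says that the Newton number of $\mathrm W_1$ is the sum of the $n$ lowest Hodge--Tate weights. So the Newton and Hodge polygons meet at the abscissa $n$, where the Hodge polygon has a vertex. Then $\mathrm W_1$ consists of the $n$ lowest slopes, which are smaller than the others. By weak admissibility it comes from a subrepresentation $r_{1,u}$ with Hodge--Tate weights $0,\dots,n-1$ (compare \cite{Hev23}). If $u\ne\wp$, then $r_{1,u}$ lifts $\rhobar_1$ by (\ref{eq:generic}).

Let $w\in\Omega$. By (iii) of Theorem \ref{thm:known}, $\cV_w$ is spanned by eigenvectors of $\rho_\pi(\phi_w^2)$ for $q_w^{2n-2}$ and $q_w^{2n}$. By (\ref{eq:form}) they are isotropic, so they are $e_\pm$ and $e_\mp$ respectively, for one choice of sign. Again by (\ref{eq:form}) we get $q_w^{2n}\beta(e_\pm,e_\mp)=-q_w^{2n-1}\beta(e_\mp,e_\pm)$. The logarithm of $\rho_\pi(\tau_w)$ divides the Frobenius eigenvalues by $q_w^2$. By admissibility it is a multiple of $Y_\pm$. So $I_{w,\pm}$ vanishes.

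Thus each piece defines a point of $R_Q$, and $R_Q^+$ acts on $\Ord_Q\otimes\Qpbar$. This action preserves $\Ord_Q$, since $R_Q^+$ is topologically generated by $T$ and by Frobenius characteristic polynomials at split places. If $f$ is fixed by $Z$, the formula for $\det\mathrm W_1$ gives (\ref{eq:Z}). It also gives the values of the $\sigma_i$, and (i) follows. Finally, the irreducible representations of $M$ with a non-zero $H$-fixed vector lie in finitely many Bernstein components. This proves (ii), where the twist by $\Psi^{-1}$ at $\wp$ comes from the action of $M$ on $\Zp$.
\end{proof}

\begin{lem}\label{lem:free}
Let $H\subset M_0$ be an open subgroup and $Q=Q_k$ with $k$ large. Then $\Hom_\cO(\Ord_Q^H,\cO)$ is finite free over $\cO[\Delta_Q][[T]]$, and its quotient by $\fa$ is $\Hom_\cO(\Ord^H,\cO)$.
\end{lem}
\begin{proof}
The elements of finite order of the rational unitary group have bounded order. So they have trivial image in $\Zp$, and also in $\Delta_Q$ because $q_v\equiv1$ mod $p^{2k}$. Hence $\Delta_Q\times\Zp$ acts freely on the quotient by $HN_0$ of the cover of $\bX$ of level $Q$. Our module is a direct summand of the measures on this quotient, so it is pro-free. It is finitely generated by admissibility and Nakayama's lemma. The last assertion follows from $\Ord_Q^{\Delta_Q}\cong\Ord$.
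\end{proof}

\subsection{Smith theory}\label{sec:smith}

We compute the Tate cohomology of $\Ord$ for $s_1$ and $s_2$.\bigskip

For $i=1,2$ we set
\[\cB_i:=\big(\cA_1\otimes_\F\cA_2\otimes_\F\cC(\Zp,\F)\big)^{\oplus2^{\vert\Omega\vert-1}}.\]
At $u\in S\setminus\{\wp\}$ the $j$-th block of $M$ acts on $\cA_j$. At $\wp$ the \emph{first} block acts on $\cA_i$, and the second block acts on $\cA_{3-i}\otimes\cC(\Zp,\F)$. The Hecke polynomials in $2n$ variables act on $\cB_i$ as the products of those of $\cA_1$ and $\cA_2$. We write $\mathrm{Nm}_i:=1+s_i+\cdots+s_i^{p-1}$.

\begin{thm}\label{thm:smith}
There is a map $\Br_i:\Ord^{s_i=1}\rightarrow\cB_i$, which commutes with $M$, $T$ and the Hecke operators, such that for any closed subgroup $H$ of $M_0$:
\begin{enumerate}[label=(\roman*)]
\item if $s_i\in H$, then $\Br_i(\Ord^H)=\cB_i^H$;
\item if $H$ is torsion free, the kernel of $\Br_i$ on $(\Ord^H)^{s_i=1}$ is $\mathrm{Nm}_i(\Ord^H)$.
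\end{enumerate}
In particular $\widehat H^0(\langle s_i\rangle,\Ord)\cong\cB_i$.
\end{thm}
\begin{proof}
We write $s$ for $s_i$. It acts on the abelian group $N$ by primitive $p$-th roots of unity. So its fixed points on $N/N_0$ are $N_1/N_0$, where $N_1:=(\zeta_p-1)^{-1}N_0$.\bigskip

\textbf{Step 1}: We describe the fixed locus $\bX^s$.\\
A point of $X_{2n}(\Omega)$ is fixed by $s$ if and only if its lattice $L$ has an isometry $\gamma$ whose matrices in the given bases are $s$. As $p$ is invertible in $\cO_F[1/S]$, the lattice $L$ is then the orthogonal sum of $L_1:=\ker(\gamma-1)$ and of the other eigenspace $L_2$ of $\gamma$. Both have rank $n$, and the bases split accordingly. Hence
\[\bX^s=\coprod_{\Omega'}X_n(\Omega')\times X_n(\Omega\setminus\Omega')\times\Zp,\]
where $\Omega'$ runs through the subsets of $\Omega$ of even cardinality. The $j$-th block of $M$ acts on the basis of $L_j$, except at $\wp$ when $i=2$, where the two blocks are exchanged.

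Let the Hecke polynomials act on $\cC(\bX^s,\F)$ as products. By Theorem \ref{thm:known} and the Brauer--Nesbitt theorem, localizing at $\fm_{\rhobar_1\oplus\rhobar_2}$ leaves the two pairs of maximal ideals $(\fm_1,\fm_2)$ and $(\fm_2,\fm_1)$. For $u\in S\setminus\{\wp\}$, the element $z_u$ has generalized eigenvalue $\det\rhobar_1(\phi_u)$ on the first pair, and $\det\rhobar_2(\phi_u)\ne\det\rhobar_1(\phi_u)$ on the second. The element $z_\wp$ has generalized eigenvalue $\det\rbar(\phi_\wp)$ on both. With Lemma \ref{lem:special} we obtain $\cC(\bX^s,\F)_\fn\cong\cB_i$.\bigskip

\textbf{Step 2}: We define $\Br_i$.\\
For $f\in\cC(\bX/N_0,\cO)$ fixed by $s$ and $x\in\bX^s$, we set
\[\Br_i(f)(x):=\sum_{\nu\in N_1/N_0}f(x\nu)\ \bmod p.\]
The function $\nu\mapsto f(x\nu)$ on $N/N_0$ is invariant under conjugation by $s$. So its sum over a finite $s$-stable set is congruent mod $p$ to its sum over the fixed points of that set. If $mN_0m^{-1}\subset N_0$, we deduce
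\[\Br_i([m]f)(x)=\sum_{\nu\in m^{-1}N_1m/N_0}f(xm\nu)=\Br_i(f)(xm).\]
Similarly, at a split place $u\notin S$, $\Br_i(T_u^{(j)}f)(x)$ is a sum over the neighbours of $L$ of type $j$, and the summand is invariant under $\gamma$. Mod $p$ only the $\gamma$-stable neighbours remain. These are the sums of a neighbour of $L_1$ and of a neighbour of $L_2$. So $T_u^{(j)}$ corresponds to $\sum_{j'+j''=j}T_u^{(j')}\otimes T_u^{(j'')}$, which is the Brauer homomorphism of \cite{TV16}. As $q_u\equiv1$ mod $p$, the Hecke polynomial corresponds to the product of the two Hecke polynomials. Localizing at $\fn$ gives the map of the statement.\bigskip

\textbf{Step 3}: We prove (i).\\
Since stabilizers are discrete, an element of a compact subgroup of $P$ which has a fixed point in $\bX$ has finite order. If $x$ and $x\nu$ both lie in $\bX^s$ for some $\nu\in N_1$, then $\nu s\nu^{-1}s^{-1}\in N_0$ fixes $x$. So it is trivial, and $\nu=1$. Hence $\bX^s\times N_1\rightarrow\bX$ is a closed embedding.

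Let $\varphi\in\cB_i^H$ and lift it to an $H$-invariant function $\widetilde\varphi\in\cC(\bX^s,\cO)$. Define $f(x\nu)$ to be $\widetilde\varphi(x)$ if $\nu\in N_0$, and $0$ if $\nu\in N_1\setminus N_0$. This is a locally constant function on a closed subset of the profinite set $\bX/HN_0$. Extend it to $\bX/HN_0$ and project it to $\Ord$. The result is a preimage of $\varphi$.\bigskip

\textbf{Step 4}: We prove (ii).\\
Norms are in the kernel, since $s$ acts trivially on $\bX^sN_1/N_0$. For the converse, we first show that the fixed points of $s$ on $\bX/HN_0$ come from $\bX^sN_1$. Suppose that $xs=xm\nu$ with $m\in H$ and $\nu\in N_0$. Then $m\nu s^{-1}$ has finite order. As $s$ is central in $M$ and $H$ is torsion free, $m=1$. We can write $\nu s^{-1}=\nu_1^{-1}s^{-1}\nu_1$ with $\nu_1\in N_1$, and then $x\nu_1^{-1}\in\bX^s$.

Let $z$ be a power of $\prod_uz_u$ such that $zN_1z^{-1}\subset N_0$. Let $f\in(\Ord^H)^{s=1}$, $x\in\bX^s$ and $\nu\in N_1$. Then $([z]f)(x\nu)$ is the sum of the $f(xz\nu')$ for $\nu'$ in the $s$-stable set $z^{-1}\nu N_0z/N_0$. This set contains $N_1/N_0$ if $\nu\in N_0$, and does not meet it otherwise. So $([z]f)(x\nu)$ is congruent mod $p$ to $\Br_i(f)(xz)$ or to $0$.

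If $\Br_i(f)=0$, the function $[z]f$ on $\bX/HN_0$ is therefore divisible by $p$ on an $s$-stable open and closed set containing all the fixed points. On that set it is the norm of $[z]f/p$. On the complement $s$ acts freely, so it is a norm there as well. Projecting to $\Ord$ and applying $[z]^{-1}$ gives $f\in\mathrm{Nm}_i(\Ord^H)$.
\end{proof}

\subsection{Proof of the main result}\label{sec:main}

We prove Theorem \ref{thm:main} and give a corollary.\bigskip

Let $\pi\in\JH(\cA_1^{U_1}[\fm_1])$. By (\ref{eq:JH}) and by symmetry, it is enough to prove that $\pi\in\JH(\cA_2^{U_2})$. Let $I$ be an injective envelope of $\pi$ in the category of all $\cO[\GL_n(K)]$-modules, and set
\[\cF(V):=\Hom_{\cO[\GL_n(K)]}(V,I).\]
The functor $\cF$ is exact, and $\cF(V)\ne0$ if and only if $\pi$ is a subquotient of $V$. So we can choose $f_1\in\cA_1^{U_1}[\fm_1]$, $\alpha\in\cF(\cA_1)$ and an $\cO$-linear map $\lambda:I\rightarrow E/\cO$ such that $\lambda(\alpha(f_1))\ne0$. We also choose a non-zero $f_2\in\cA_2^{U_2}[\fm_2]$.\bigskip

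Let $H_0$ be a torsion free open subgroup of $\GL_n(\cO_K)$ which fixes $f_1$ and $f_2$. We take for $Z$ the group of scalars in $H_0$, and define
\[\cS_Q:=\Ord_Q^{\,\mu Z\times\mu H_0\times U_1\times U_2},\qquad\cM_Q:=\Hom_\cO(\cS_Q^{H_0},\cO).\]
Here $\mu Z\times\mu H_0$ sits in the two blocks at $\wp$, and $U_1\times U_2$ in the two blocks at the other places. The module $\cS_Q$ is a smooth representation of the first block $\GL_n(K)$, and the invariants $\cS_Q^{H_0}$ are taken for this action. We drop the index $Q$ when $Q=\emptyset$. Composing with $\lambda$ and restricting gives an $R_Q^+$-linear map
\begin{equation}\label{eq:lambda}
\cF(\cS_Q\otimes E/\cO)\longrightarrow\Hom_\cO(\cS_Q^{H_0}\otimes E/\cO,E/\cO)=\cM_Q.
\end{equation}

\noindent\textbf{Step 1: An element supported on the first branch.}\\
We construct $\theta\in\cF(\cS\otimes E/\cO)$ whose image $m\in\cM$ has annihilator contained in $\fp_1$.

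Let $\cE\subset\cA_2\otimes\cC(\Zp,\F)$ be the space of functions $(x,y)\mapsto f_2(x)\varphi(y+\psi(\det x))$ with $\varphi\in\cC(\Zp,\F)$. They are fixed by $\mu H_0\times U_2$, and the dual of $\cE$ is free of rank $1$ over $\F[[T]]$. By (i) of Theorem \ref{thm:smith}, the subspace $f_1\otimes\cE$ of the first summand of $\cB_1$ lies in $\Br_1(\cS^{H_0})$. The Hecke polynomials act on it as the characteristic polynomials of $\varrho_1$. So $R_\emptyset^+$ acts on it through $R_\emptyset^+/\fp_1=\F[[T]]$.

Choose a linear form $\lambda_2$ on $\cA_2\otimes\cC(\Zp,\F)$ which is non-zero on $\cE$. Composing $\Br_1$ with $\alpha\otimes\lambda_2$ on the first summand gives a $\GL_n(K)$-equivariant map $\cS/p\rightarrow I$. Let $\theta$ be an extension of this map to $\cS\otimes E/\cO$. The linear form $m$ mod $p$ factors through $\Br_1(\cS^{H_0})$ and is non-zero on $f_1\otimes\cE$. So an element of $R_\emptyset^+$ which kills $m$ kills a non-zero element of $\F[[T]]$, and lies in $\fp_1$.\bigskip

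\noindent\textbf{Step 2: Case (a) of Proposition \ref{prop:selmer} holds.}\\
By Step 1 the annihilator of $\cS$ is contained in $\fp_1$. So $\fp_1$ is in the Zariski closure of the eigenvalues of $R_\emptyset^+$ on $\cS\otimes\Qpbar$. The corresponding classical points satisfy $\sigma_1=1$. By Lemma \ref{lem:fiber}, $\ell_1$ lies in the Zariski closure of those at which some fixed $I_\epsilon$ vanishes. This closure is reduced and flat over $\cO$. In case (b), parts (i) and (iii) of Proposition \ref{prop:J} would give $p^e=0$ in its local ring at $\ell_1$, which is absurd.\bigskip

\noindent\textbf{Step 3: Near the second branch, everything mod $p$ comes from $\cA_2$.}\\
We show that there is $h\in R_\emptyset^+\setminus\fp_2$ which kills the kernel of $\Br_2:\cS/p\rightarrow\cB_2$.

For each $\epsilon$, consider the Zariski closure in $\cY_\emptyset$ of the classical points at which $I_\epsilon$ vanishes and $\sigma_2\ne1$. It is reduced and flat over $\cO$, and the function $1+\sigma_2+\cdots+\sigma_2^{p^e-1}$ vanishes on it. Suppose that it contains $\ell_2$. By (i) and (ii) of Proposition \ref{prop:J}, we have $\sigma_2\equiv1$ mod $p^e$ in its local ring at $\ell_2$. As $p$ is odd, the above sum is then a unit multiple of $p^e$, a contradiction.

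By Lemma \ref{lem:fiber}, the image of these closures in $\Spec R_\emptyset^+$ is a closed subset which does not contain $\fp_2$. Let $h\notin\fp_2$ vanish on it. By Proposition \ref{prop:classical}, $\widetilde s_2$ acts trivially on $h\,\Ord^Z$, and so does $s_2$. Now let $f\in\cS$ with $\Br_2(f)=0$. By (ii) of Theorem \ref{thm:smith} we have $f=\mathrm{Nm}_2(f')$ with $f'\in\Ord^Z$. So $hf=\mathrm{Nm}_2(hf')=p\,hf'$. As $\Ord$ is torsion free, $hf\in p\cS$, as required.

It follows that the representation $h(\cS/p)$ of $\GL_n(K)$ is a quotient of $\Br_2(\cS)$. The latter is contained in $\cB_2^{U_2}$, which is a direct sum of copies of $\cA_2^{U_2}$. Therefore
\begin{equation}\label{eq:killed}
\text{if }\pi\notin\JH(\cA_2^{U_2})\text{, then }h\,\cF(\cS/p)=0.
\end{equation}

\noindent\textbf{Step 4: Patching.}\\
Choose $B$ as in (ii) of Proposition \ref{prop:classical} for $H=\mu H_0\times\mu H_0\times U_1\times U_2$. The $B_{j,u}$ are non-zero because $\cM\ne0$. The ring $(R^B_{Q_k})^+$ acts on $\cM_{Q_k}$. Fix surjections $\Zp^b\twoheadrightarrow\Delta_{Q_k}$ and set $S_\infty:=\cO[[\Zp^b]][[T]]$, a regular ring of dimension $b+2$. We get a morphism $S_\infty\rightarrow R_\infty^+$. We still write $\fa$ for the augmentation ideal of $\Zp^b$. By Lemma \ref{lem:free}, the limit $\cM_\infty$ of the $\cM_{Q_k}$ is an $R_\infty^+$-module which is finite free over $S_\infty$, and $\cM_\infty/\fa=\cM$.

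We have $\cS\otimes E/\cO=(\cS_{Q_k}\otimes E/\cO)[\fa]$. Since $I$ is injective, $\theta$ extends to an element $\theta_k$ of $\cF_k:=\cF(\cS_{Q_k}\otimes E/\cO)$, and
\begin{equation}\label{eq:coinv}
\cF_k/(p,\fa)\cF_k=\cF(\cS/p).
\end{equation}
Let $m_\infty\in\cM_\infty$ be the limit of the images of the $\theta_k$ under (\ref{eq:lambda}). It lifts $m$, so by Step 1 the support of $R_\infty^+m_\infty$ contains $\fp_1$. This module is finite and torsion free over $S_\infty$. So each irreducible component of its support has dimension $b+2$ and generic point of characteristic $0$. By Step 2 and Theorem \ref{thm:connect}, the support of $R_\infty^+m_\infty$ contains $\fp_2$.

Suppose that $\pi\notin\JH(\cA_2^{U_2})$. Lift $h$ to $h_k\in R_{Q_k}^+$, and let $h_\infty\in R_\infty^+\setminus\fp_2$ be the limit. By (\ref{eq:killed}) and (\ref{eq:coinv}) we have $h_k\cF_k\subset(p,\fa)\cF_k$. Hence $h_k^j\theta_k\in(p,\fa)^j\cF_k$ for all $j$ and $k$. Applying (\ref{eq:lambda}) and passing to the limit, we get
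\[h_\infty^jm_\infty\in(p,\fa)^j\cM_\infty\qquad\text{for all }j\geq1.\]
Now $(p,\fa)\subset\fp_2$, while $h_\infty$ is a unit at $\fp_2$. By Krull's intersection theorem, $m_\infty$ vanishes in the localization of $\cM_\infty$ at $\fp_2$. This is a contradiction, and Theorem \ref{thm:main} is proved.\qed

\begin{cor}\label{cor:main}
Let $\rbar:G_K\rightarrow\GL_n(\F)$ satisfy $\End_{G_K}(\rbar)=\F$. Consider the pairs $(U,\rhobar)$ where $\rhobar$ has large image, $\rhobar\vert_{G_K}\cong\rbar$ and $\Pi(U,\rhobar)\ne0$. Assume that at least two projective kernels occur among these $\rhobar$. Then the set $\JH(\Pi(U,\rhobar))$ is the same for all these pairs. It contains the irreducible subquotients of the reduction of the unit ball of the Hecke eigenspace, in the completed $H^0$ of level $U$, of any lift $\rho:G_F\rightarrow\GL_n(\cO)$ of $\rhobar$.
\end{cor}
\begin{proof}
Two pairs with the same projective kernel can both be compared, by Theorem \ref{thm:main}, with a pair having another kernel. The reduction of the unit ball embeds into $\Pi(U,\rhobar)$.
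\end{proof}

\begin{rem}\label{rem:hyp}
The assumption $\zeta_p\in F$ provides the rational isometries $\gamma$ in the proof of Theorem \ref{thm:smith}. The assumption that $n$ is odd provides the admissible places: if $n$ is even, $1$ is never a simple eigenvalue of $\rhobar_j(\phi_w^2)$. The assumption $\End_{G_K}(\rbar)=\F$ is what makes the split locus a hypersurface $t=0$ in the proof of Theorem \ref{thm:connect}. We do not know how to remove any of the three.
\end{rem}

\begin{thebibliography}{BHHMS}

\bibitem[ANT20]{ANT20} P.~Allen, J.~Newton, J.~Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations, II}, Compositio Math.\ 156 (2020).

\bibitem[BC11]{BC11} J.~Bella\"iche, G.~Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compositio Math.\ 147 (2011).

\bibitem[BeD05]{BeD05} M.~Bertolini, H.~Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Zp$-extensions}, Ann.\ of Math.\ 162 (2005).

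\bibitem[BD20]{BD20} C.~Breuil, Y.~Ding, \emph{Higher $\mathcal L$-invariants for $\GL_3(\Qp)$ and local-global compatibility}, Cambridge J.\ Math.\ 8 (2020).

\bibitem[BD25]{BD25} C.~Breuil, Y.~Ding, \emph{Hodge filtration and crystalline representations of $\GL_n$}, arXiv preprint, December 2025.

\bibitem[BH+26]{BH+26} C.~Breuil, F.~Herzig, Y.~Hu, K.~Kozio\l, S.~Morra, B.~Schraen, S.~W.~Shin, \emph{To be or not to be local}, arXiv:2606.28818.

\bibitem[BHHMS]{BHHMS} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra, B.~Schraen, \emph{Multivariable $(\varphi,\cO_K^\times)$-modules and local-global compatibility}, arXiv preprint, 2022.

\bibitem[Ca14]{Ca14} A.~Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).

\bibitem[CPS75]{CPS75} E.~Cline, B.~Parshall, L.~Scott, \emph{Cohomology of finite groups of Lie type, I}, Publ.\ Math.\ IH\'ES 45 (1975).

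\bibitem[CHT08]{CHT08} L.~Clozel, M.~Harris, R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ.\ Math.\ IH\'ES 108 (2008).

\bibitem[Di25]{Di25} Y.~Ding, \emph{$p$-adic Hodge parameters in the crystabelline representations of $\GL_n$}, Publ.\ Math.\ IH\'ES (2025).

\bibitem[DL21]{DL21} A.~Dotto, D.~Le, \emph{Diagrams in the mod $p$ cohomology of Shimura curves}, Compositio Math.\ 157 (2021).

\bibitem[Em10]{Em10} M.~Emerton, \emph{Ordinary parts of admissible representations of $p$-adic reductive groups I}, Ast\'erisque 331 (2010).

\bibitem[Em11]{Em11} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_2/\Q$}, preprint, 2011.

\bibitem[Ge11]{Ge11} T.~Gee, \emph{Automorphic lifts of prescribed types}, Math.\ Ann.\ 350 (2011).

\bibitem[He26a]{He26a} Y.~He, \emph{Toward the $p$-adic Hodge parameters in the potentially crystalline representations of $\GL_n$}, arXiv:2602.21063.

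\bibitem[He26b]{He26b} Y.~He, \emph{Towards the $p$-adic Hodge parameters in semistable representations of $\GL_n(\Qp)$}, arXiv:2604.01846.

\bibitem[Hev23]{Hev23} B.~Hevesi, \emph{Ordinary parts and local-global compatibility at $\ell=p$}, arXiv:2311.13514.

\bibitem[KMSW]{KMSW} T.~Kaletha, A.~M\'inguez, S.~W.~Shin, P.-J.~White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.

\bibitem[KT17]{KT17} C.~Khare, J.~Thorne, \emph{Potential automorphy and the Leopoldt conjecture}, Amer.\ J.\ Math.\ 139 (2017).

\bibitem[Ki08]{Ki08} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J.\ Amer.\ Math.\ Soc.\ 21 (2008).

\bibitem[Ki09]{Ki09} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann.\ of Math.\ 170 (2009).

\bibitem[La11]{La11} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press, 2011.

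\bibitem[LTXZZ]{LTXZZ} Y.~Liu, Y.~Tian, L.~Xiao, W.~Zhang, X.~Zhu, \emph{On the Beilinson--Bloch--Kato conjecture for Rankin--Selberg motives}, Invent.\ Math.\ 228 (2022).

\bibitem[MR07]{MR07} B.~Mazur, K.~Rubin, \emph{Finding large Selmer rank via an arithmetic theory of local constants}, Ann.\ of Math.\ 166 (2007).

\bibitem[Mo15]{Mo15} C.~P.~Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem.\ Amer.\ Math.\ Soc.\ 235 (2015).

\bibitem[Pa13]{Pa13} V.~Pa\v{s}k\=unas, \emph{The image of Colmez's Montreal functor}, Publ.\ Math.\ IH\'ES 118 (2013).

\bibitem[Sc18]{Sc18} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 51 (2018).

\bibitem[TV16]{TV16} D.~Treumann, A.~Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann.\ of Math.\ 183 (2016).

\end{thebibliography}

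\end{document}
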